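\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[bookmarks=true]{hyperref}
\hypersetup{colorlinks,citecolor=blue,linkcolor=blue}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{main}{Theorem}

\theoremstyle{definition}
\newtheorem*{question*}{Question}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\absys}{absys}
\DeclareMathOperator{\sys}{sys}

\def\Hy{\mathcal{H}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cS{\mathcal{S}}
\def\G{\mathrm{G}}
\def\sV{\mathsf{V}}
\def\sW{\mathsf{W}}
\def\sX{\mathsf{X}}
\def\p{\mathfrak{p}}
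\def\A{{\mathbb A}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}

\begin{document}
\title[Exact growth of systoles of hyperbolic manifolds]{Exact growth of $k$-dimensional systoles in congruence coverings of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of growth of the absolute $k$-dimensional systole in the principal congruence coverings of prime level of a closed arithmetic hyperbolic $n$-manifold, for all $k\ge\frac{79}{80}n$. Up to constant factors, it is the volume of a totally geodesic submanifold of the least available dimension $\ge k$. We also prove that for $n\ge 11$ the $(n-1)$-dimensional systole grows linearly along all congruence coverings if and only if the manifold has no closed totally geodesic hypersurface. The proofs use the theta correspondence and a sharp fourth moment inequality on finite orthogonal groups.
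\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $M=\Gamma\backslash\Hy^n$ be a closed arithmetic hyperbolic manifold defined by a congruence subgroup $\Gamma$. For $n\ge 8$ these manifolds form two families. Those of the \emph{simplest type} come from quadratic forms. Those of the \emph{second type} come from skew-hermitian forms over quaternion division algebras and exist only for odd $n$. We recall both constructions in Section~\ref{sec:arith}. A prime ideal $\p$ of large norm in the field of definition gives a principal congruence covering $M_\p\to M$, whose degree we denote by $d_\p$. Call a $k$-dimensional subpolyhedron of a manifold \emph{essential} if no homotopy moves it into a subpolyhedron of dimension $k-1$. The infimum of the volumes of such subpolyhedra is the \emph{absolute systole} $\absys_k$. Gromov asked how it grows along congruence coverings \cite[pp.~338--339]{Gr96}. The growth is logarithmic in the degree for $k=1$ and linear for $k=n$, so the question is about the dimensions in between.

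Belolipetsky and Weinberger \cite{BW24} showed that above the real rank the systole of an arithmetic locally symmetric space lies between two powers of the degree; for hyperbolic manifolds see also Guth and Lubotzky \cite{GL14}. The two exponents are far apart. The lower bound counts the volume inside one embedded ball. For the simplest type, with the optimal estimate of the injectivity radius \cite{Mu19}, this gives the exponent $4(k-1)/n(n+1)$, which is less than $4/n$. The upper exponent is close to $1$ when $k$ is close to $n$. Our main result closes this gap in a fixed proportion of the dimensions.

\begin{main}\label{thmA}
Let $M$ be a closed congruence arithmetic hyperbolic $n$-manifold and let $\frac{79}{80}n\le k<n$. Put $\bar k=k+1$ if $M$ is of the second type and $k$ is even, and put $\bar k=k$ otherwise. Then
$$\absys_k(M_\p)\asymp d_\p^{\;\bar k(\bar k+1)/n(n+1)},$$
with the implied constants depending only on $M$.
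\end{main}

The number $\bar k$ is the least dimension $\ge k$ of a closed immersed totally geodesic submanifold of $M$ (cf.\ \cite{BBKS}), and the right hand side is the order of the volume of its lift to $M_\p$. Thus no essential subset is much smaller than the geodesic ones. The same lower bound holds for all closed minimal submanifolds. To our knowledge, the order of growth was not previously known for any real hyperbolic manifold and any $1<k<n$.

Manifolds of the second type have no closed totally geodesic hypersurfaces. This led Belolipetsky and Weinberger to ask whether their systoles grow much faster, and whether an intermediate systole can ever grow linearly \cite[Section~4]{BW24}. In codimension one we can answer this for arbitrary levels and in much lower dimensions.

\begin{main}\label{thmB}
For each odd $n\ge 11$ there is $a_n>0$ such that every closed minimal hypersurface in a closed congruence hyperbolic $n$-manifold $M$ of the second type has volume at least $a_n\vol(M)$. For any closed congruence hyperbolic manifold $M$ of dimension $n\ge 11$, the systole $\absys_{n-1}$ grows linearly along all congruence coverings of $M$ if and only if $M$ has no closed immersed totally geodesic hypersurface.
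\end{main}

The first examples of linear growth were found by Fr\k{a}czyk and Lowe, who treated octonionic hyperbolic manifolds \cite{FL24} and then minimal submanifolds in the spaces of split groups of large rank \cite{FL26}. They compare the volume growth of a minimal submanifold with the decay of matrix coefficients, and this idea is our starting point. Their groups have property~(T), and their results hold for all finite coverings. Theorem~\ref{thmB} is false for general coverings (see Section~\ref{rem:cong}). For real hyperbolic manifolds the comparison shows only that a minimal submanifold of codimension $c$ correlates with Laplace eigenfunctions of eigenvalue at most $c(n-1-c)$. Our task is to find out how strongly these eigenfunctions can concentrate.

In Section~\ref{sec:theta} we show that they are theta lifts. Bergeron, Millson and M{\oe}glin \cite{BMM17} proved a result of this kind for cohomology classes. Our representations have singular infinitesimal character, and we use a different argument based on the order of a pole. We then observe that for the second type the lifts of odd rank have vanishing third moment. Such functions cannot be nearly positive, and this is the source of Theorem~\ref{thmB} and of the parity condition in Theorem~\ref{thmA}. In Section~\ref{sec:moment} we prove a sharp $L^4$ inequality for matrix coefficients of small representations of $\SO_m(\F_q)$, which supplies the exponent. The two theorems are proved in Section~\ref{sec:absys}, and Section~\ref{sec:homsys} gives their consequences for homological systoles.

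We use two published consequences \cite{BC13, Sh24} of Arthur's work on classical groups \cite{Ar13}. Like that work, they rest on the stabilized twisted trace formula. The weighted fundamental lemma needed for the stabilization is established in the recent preprint \cite{HD26}.

\subsection*{Notation}
Throughout, $m=n+1$, $\rho=(n-1)/2$, and $c=n-k$ is the codimension. The letter $C$ denotes positive constants which may change from line to line. All $L^p$-norms of functions on manifolds and finite groups refer to probability measures. We write $\Z_p$ for $\Z/p\Z$.

\section{Preliminaries}\label{sec:prelim}

Our general references are \cite{Si83} for varifolds and \cite{MVW87} for the Weil representation.

\subsection{Arithmetic hyperbolic manifolds}\label{sec:arith}
Let $K$ be a totally real number field with ring of adeles $\A$. Let $\sV$ be either a quadratic space of dimension $m$ over $K$ (the simplest type), or a skew-hermitian space of rank $m/2$ over a quaternion division algebra $B$ over $K$ (the second type). Let $\G$ be the identity component of its isometry group. We assume that $\G$ is anisotropic, that $\G(K_{v_0})\cong\SO(n,1)$ at one real place $v_0$, and that $\G$ is compact at the other real places. For $n\ge 8$ these groups account for all commensurability classes of closed arithmetic hyperbolic $n$-manifolds \cite{LM93, BBKS}. The algebra $B$ splits at all real places, so it ramifies at some finite place. For the simplest type, and at the places where $B$ splits, we have $\G(K_v)=\SO(\sV_v)$ for a quadratic space $\sV_v$ of dimension $m$.

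Let $C_\infty$ be a maximal connected compact subgroup of $\G(K\otimes_\Q\R)$. For a compact open subgroup $U$ of the finite adelic points put
$$X_U=\G(K)\backslash\G(\A)/C_\infty U.$$
This is a finite union of closed hyperbolic orbifolds. If the component $M=\Gamma_U\backslash\Hy^n$ of the identity is a manifold, we call it a \emph{congruence manifold}. Its \emph{congruence coverings} are given by the open subgroups of $U$.

Let $\p$ be a prime of $K$ of sufficiently large norm $q$. Then $q$ is odd and $U=U^\p\times\SO(L)$ for a unimodular lattice $L\subset\sV_\p$. Put $V=L/\p L$, and let $U(\p)$ be the kernel of the surjection $U\to\SO(V)$. The space $X_{U(\p)}$ is a finite union of congruence manifolds, on which $\SO(V)$ acts with quotient $X_U$. Its identity component is $M_\p$. By strong approximation for the spin group, the deck group of $M_\p\to M$ has index at most $2$ in $\SO(V)$. Hence
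\begin{equation}\label{eq:degree}
d_\p\asymp q^{n(n+1)/2}.
\end{equation}

\subsection{Small eigenvalues}\label{sec:spec}
Let $X$ be a finite union of congruence manifolds. For an integer $0\le j<\rho$ put
$$\lambda_j=j(n-1-j)=\rho^2-(\rho-j)^2.$$
Let $\cE_j\subset L^2(X)$ be the $\lambda_j$-eigenspace of the Laplacian $\Delta$, and let $\Pi_j$ be the orthogonal projection onto it. Bergeron and Clozel \cite{BC13} proved that \emph{every eigenvalue smaller than $\rho^2-\frac14$ is one of the $\lambda_j$}.

Let $A_R$ be the operator of averaging over balls of radius $R\ge1$ in the universal cover. It is a contraction of every $L^p(X)$. The spherical function $\varphi_\nu$ with eigenvalue $\rho^2-\nu^2$ satisfies $\varphi_\nu(r)\asymp e^{(\nu-\rho)r}$ for fixed $0<\nu\le\rho$, and it dominates $|\varphi_{\nu'}|$ when $|\mathrm{Re}\,\nu'|\le\nu$. Therefore $A_R$ acts on $\cE_j$ by a positive scalar $a_j(R)$, and for $J+1<\rho$ we have
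\begin{equation}\label{eq:spec}
a_j(R)\asymp e^{-jR},\qquad \Big\|A_R-\sum_{j\le J}a_j(R)\Pi_j\Big\|_{2\to2}\le Ce^{-(J+1)R}.
\end{equation}
The constants depend only on $n$.

\subsection{Systoles and stationary varifolds}
Let $\mu$ be the weight measure of a stationary $k$-varifold in a closed hyperbolic manifold $X$, where $1<k<n$. We do not assume that the varifold is rectifiable. Lift $\mu$ to $\Hy^n$, and let $f_\mu(x)$ be the mass of the unit ball centered at $x$. This is a bounded function on $X$, and
\begin{equation}\label{eq:mass}
\|f_\mu\|_1=\beta\,\mu(X)/\vol(X),
\end{equation}
where $\beta$ is the volume of the unit ball. The next proposition contains all the geometry that we need.

\begin{prop}\label{prop:geom}
\begin{enumerate}
\item There is $\kappa=\kappa(n)>0$ such that $f=f_\mu$ satisfies
\begin{equation}\label{eq:mono}
A_Rf\ge\kappa e^{-cR}f\quad\text{for all }R\ge2.
\end{equation}
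\item If the varifold is integral, then for some $\epsilon=\epsilon(n)>0$ we have
\begin{equation}\label{eq:conc}
\|f_\mu\|_2^2\ge\epsilon\|f_\mu\|_1.
\end{equation}
\item Every finite covering $X$ of a closed hyperbolic manifold $M$ carries a stationary $k$-varifold with $0<\mu(X)\le\absys_k(X)$ which satisfies \eqref{eq:conc} with $\epsilon=\epsilon(M)>0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) This is a form of Anderson's monotonicity formula \cite{An82}. Let $r$ be the distance from $x$, and let $\phi\ge0$ be nonincreasing. The divergence of $\phi(r)\nabla r$ along any $k$-plane is at least $\phi'+(k-1)\phi$. The singularity at $x$ is removed by an increasing cutoff, which adds a nonnegative term. By stationarity, $e^{-(k-1)r}\mu(B(x,r))$ is nondecreasing. Hence
$$\int_{B(x,R)}f\ge\beta\,\mu(B(x,R-1))\ge\beta e^{(k-1)(R-2)}f(x).$$
It remains to divide by $\vol B(x,R)\le Ce^{(n-1)R}$.

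\medskip

(2) An integral varifold has density at least $1$, so $f_\mu$ is bounded below on the support of $\mu$ by a constant depending on $n$. Two unit balls whose centers are at distance at most $1$ share a ball of radius $\frac12$. Thus $\int f_\mu^2\,d\!\vol\ge C^{-1}\int f_\mu\,d\mu$, which gives \eqref{eq:conc}.

\medskip

(3) Fix a smooth triangulation of $M$ and lift it to $X$. Consider the Lipschitz images $Y\subset X$ of finite $k$-dimensional polyhedra whose inclusion cannot be homotoped into the $(k-1)$-skeleton. Let $a\le\absys_k(X)$ be the infimum of their volumes. This class of sets is preserved by Lipschitz maps $Y\to X$ homotopic to the inclusion. Given $Y$, call a vertex \emph{heavy} if its open star meets $Y$ in volume at least $\epsilon_0$, where $\epsilon_0=\epsilon_0(M)$ is small. For $t\ge1$ let $\Omega_t$ be the union of the open stars of the vertices at combinatorial distance $\ge t$ from all heavy vertices. Put $y_t=\vol_k(Y\cap\Omega_t)$.

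Apply the radial projections of Federer and Fleming \cite{FF60} in the open simplices of $\Omega_t$ of dimensions $n,n-1,\dots,k+1$, in this order. With suitable centers, each projection multiplies the volume of the part being moved by at most a constant. Whatever lands in a $k$-simplex of $\Omega_t$ comes from the star of a vertex which is not heavy. For small $\epsilon_0$ it does not fill that simplex, so one more projection moves it into the $(k-1)$-skeleton. The resulting set $Y'$ meets $\Omega_t$ only in the $(k-1)$-skeleton. In particular, heavy vertices exist and $a\ge\epsilon_0$.

New volume outside $\Omega_t$ comes only from the simplices in $\Omega_t\smallsetminus\Omega_{t+1}$. Therefore, with $C=C(M)>1$,
$$a\le\vol_k(Y')\le\vol_k(Y)-y_t+C(y_t-y_{t+1}).$$
If $\vol_k(Y)\le a+\epsilon_0/4$, then induction gives
$$y_t\le(1-1/C)^{t-1}\vol_k(Y)+\epsilon_0/4.$$
So for some $t=t(M)$ the subcomplex $Z=X\smallsetminus\Omega_t$ contains half of the volume of $Y$. There are at most $(n+1)\vol_k(Y)/\epsilon_0$ heavy vertices. Hence the unit neighborhood $Z'$ of $Z$ has volume at most $Ca$.

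Now take a minimizing sequence. After passing to a subsequence, $Z$ is constant and the associated varifolds converge. The limit has mass $a$. It is stationary, since its image under an isotopy has mass at least $a$. As $Z$ is closed, $\mu(Z)\ge a/2$, and so $\int_{Z'}f_\mu\ge\beta a/2$. The Cauchy--Schwarz inequality on $Z'$ now gives \eqref{eq:conc}.
\end{proof}

\section{Theta rank}\label{sec:theta}

Let $\sW_j$ be the symplectic space of dimension $2j$ over $K$ for the simplest type, and the hermitian space $\langle1,\dots,1\rangle$ of rank $j$ over $B$ for the second type. For a finite place $v$, let $\omega_{j,v}$ be the smooth Weil representation of the pair $(\sV,\sW_j)$, restricted to $\G(K_v)$. When $\G(K_v)=\SO(\sV_v)$, this is the linear action on the Schwartz space $\cS(\sV_v^j)$. At every finite place $\omega_{j,v}$ is isomorphic to its complex conjugate, and $\omega_{i,v}\otimes\omega_{j,v}=\omega_{i+j,v}$.

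An \emph{automorphic representation} will mean an irreducible constituent $\pi$ of $L^2(\G(K)\backslash\G(\A))$. It is cuspidal because $\G$ is anisotropic. For a Hecke character $\chi$ with $\chi^2=1$, we write $\pi\otimes\chi$ for the twist of $\pi$ by the composite of $\chi$ with the spinor norm. At an unramified place this multiplies the Satake parameter by the value of $\chi_v$ on a uniformizer.

We define the \emph{theta rank} of $\pi$ as the least $j$ for which there is a twist $\pi\otimes\chi$ whose component at every finite place $v$ is a quotient of $\omega_{j,v}$. It is invariant under twisting and under complex conjugation. We will use the following known results.

\begin{itemize}
\item[(A)] \emph{Weak transfer} \cite{BC13, Sh24}. Given $\pi$, there is a finite family of pairs $(\tau_i,b_i)$, stable under duality, where $\tau_i$ is a unitary cuspidal representation of $\GL_{n_i}(\A)$ and $\sum n_ib_i=2\lfloor m/2\rfloor$, such that for a finite set $S$ of places
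$$L^S(s,\pi)=\prod_i\prod_{l=0}^{b_i-1}L^S\Big(s+l-\frac{b_i-1}{2},\tau_i\Big).$$
This identity of standard $L$-functions holds place by place.

\item[(B)] \emph{The Jacquet--Shalika bounds} \cite{JS76, JS81}. The functions $L^S(s,\tau_i)$ have no zeros in $\mathrm{Re}\,s\ge1$. The Satake eigenvalues of $\tau_{i,v}$ have modulus less than $q_v^{1/2}$, where $q_v$ is the norm of $v$.

\item[(C)] \emph{Poles and theta lifts} (Yamana \cite{Ya14}; for the quaternionic Siegel--Weil formula see \cite{Ya13}). Let $L(s,\pi)$ be the complete standard $L$-function, defined by the doubling method. Its local factors have no zeros and are compatible with the Langlands classification. Its poles in $\mathrm{Re}\,s>1$ are simple and have the form $m/2-j$ with an integer $j\ge0$. If there is such a pole, then a suitable extension of $\pi$ to the full isometry group has a nonzero global theta lift to $\sW_j$. In particular, $\pi_v$ is then a quotient of $\omega_{j,v}$ for every finite $v$.

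\item[(D)] \emph{The unramified correspondence} \cite{Ra82, Ku86}. If $\pi$ has such a lift to $\sW_j$ and $j<m/2-1$, then $q_v^{m/2-1-j}$ is a Satake eigenvalue of $\pi_v$ for almost all $v$.
\end{itemize}

\begin{prop}\label{prop:rank}
Let $n>4j+5$. If $\pi$ contains a nonzero $C_\infty$-invariant function with Laplace eigenvalue $\lambda_j$, then its theta rank is at most $j$.
\end{prop}

\begin{proof}
Put $\nu=\rho-j=m/2-1-j$. Then $2\nu$ is an integer and $2\nu-1>m/2$. The component $\pi_{v_0}$ is the Langlands quotient attached to the character $|\cdot|^\nu$ or $\mathrm{sgn}\,|\cdot|^\nu$ of the Levi subgroup $\R^\times\times\SO(n-1)$. After twisting we may assume that it is $|\cdot|^\nu$. Then $L(s,\pi_{v_0})$ contains the factor $\Gamma(\frac{s-\nu}2)$ and has a pole at $s=\nu$.

Let $b$ be the largest of the numbers $b_i$ in (A). Suppose that $b\ge2\nu-1$. Then $b>m/2$, so $b$ occurs in just one pair $(\chi,b)$, and $\chi$ is a character with $\chi^2=1$. By (A) and (B),
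\begin{equation}\label{eq:pole}
L^S(s,\pi\otimes\chi)\text{ has a pole at }s=(b+1)/2.
\end{equation}
The complete $L$-function has a pole at the same point. By (C), the theta rank is at most the integer $m/2-(b+1)/2$. If $b>2\nu-1$, this integer is less than $m/2-\nu=j+1$ and we are done.

It remains to exclude the case $b\le2\nu-1$. In this case $L^S(s,\pi)$ has no zero at $s=\nu$, by (B). Because of the factor at $v_0$, the function $L(s,\pi)$ has a pole at $\nu=m/2-(j+1)$. By (C) and (D), the number $q_v^{\nu-1}$ is a Satake eigenvalue for almost all $v$. A pair $(\tau_i,b_i)$ contributes eigenvalues of modulus less than $q_v^{b_i/2}$, so this eigenvalue must come from a pair with $b_i>2\nu-2$. Hence $b=2\nu-1$, and the eigenvalue comes from $(\chi,b)$. Since the eigenvalue is positive for almost all $v$, we get $\chi=1$. Now \eqref{eq:pole} says that $L^S(s,\pi)$ also has a pole at $\nu$. Thus $L(s,\pi)$ has a pole of order at least two, contrary to (C).
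\end{proof}

We need two properties of the representations of small theta rank. The first concerns the place $\p$.

\begin{lemma}\label{lem:level}
If $\pi$ has theta rank at most $j$, then every irreducible constituent of the $\SO(V)$-module $\pi^{U(\p)}$ occurs in the permutation representation $\ell^2(V^j)$ or in its twist by the spinor character of $\SO(V)$.
\end{lemma}

\begin{proof}
As $\ell^2(V^{j-1})\subset\ell^2(V^j)$, we may assume that the rank is $j$. Since $q$ is odd, a twist of $\pi$ changes the action of $\SO(L)$ at most by the spinor character of $\SO(V)$. Let $U_1$ be the kernel of $\SO(L)\to\SO(V)$. Taking $U_1$-invariants is exact, so it suffices to consider $\cS(\sV_\p^j)^{U_1}$. By restricting functions to the $\SO(L)$-orbits, we see that each of its irreducible constituents occurs in $\ell^2(\SO(V)/\bar H)$, where $\bar H$ is the image of the stabilizer $H\subset\SO(L)$ of some point of $\sV_\p^j$.

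The group $H$ is the pointwise stabilizer of a primitive sublattice of $L$ of rank at most $j$. Let $V'\subset V$ be the reduction of this sublattice. Every linear map $\phi:V'\to V$ with $(\phi x,y)+(x,\phi y)=0$ on $V'$ extends to an element of $\mathfrak{so}(V)$. By Hensel's lemma, $\bar H$ is therefore the full pointwise stabilizer of $V'$. So $\SO(V)/\bar H$ is an orbit in $V^j$.
\end{proof}

The second property concerns a place where $B$ ramifies. Its proof is a variant of the classical argument on the first occurrence of the trivial representation in a Witt tower (cf.\ \cite{Ku86, SZ15}).

\begin{prop}\label{prop:cubic}
Let $\G$ be of the second type, let $c$ be odd, and let $n\ge6c+5$. If $F_1,F_2,F_3$ are smooth vectors in automorphic representations of theta rank $c$, then
$$\int_{\G(K)\backslash\G(\A)}F_1F_2F_3=0.$$
\end{prop}

\begin{proof}
Let $v$ be a finite place where $B$ ramifies, and put $w=3c$. A nonzero integral gives a nonzero invariant trilinear form on the three local components at $v$. This gives a nonzero functional on $\omega_{w,v}$ which transforms under $\G(K_v)$ by a unitary character. We show that no such functional exists. From now on all spaces are taken over $B_v$.

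An anisotropic skew-hermitian space over $B_v$ has rank at most $3$ \cite[Chapter~10, \S3]{Sc85}. Since $m/2\ge w+3$ and $w$ is odd, $\sV$ has a totally isotropic subspace $\sX$ of rank greater than $w/2$. The associated mixed model is
$$\omega_{w,v}=\cS(\Hom(\sX,\sW_w))\otimes\omega_0.$$
Here $g\in\GL(\sX)$ acts on the first factor by $\varphi(x)\mapsto|\Nrd g|^{w}\varphi(xg)$, up to a unitary character. The center of the unipotent radical of the stabilizer of $\sX$ acts through multiplication by the additive characters of the Gram matrix of $x$. A character of $\G(K_v)$ is trivial on this unipotent group. Fixing a suitable vector in $\omega_0$, we thus obtain a nonzero distribution $T$ which is supported on the maps $x$ with totally isotropic image and satisfies
\begin{equation}\label{eq:equiv}
T(\varphi(\cdot\,g))=\xi(g)\,|\Nrd g|^{-w}\,T(\varphi)
\end{equation}
for a unitary character $\xi$.

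Let $t\le w/2$ be the largest rank of a map in the support of $T$. Restrict $T$ to the maps of rank $t$, and apply the localization principle \cite[\S6]{BZ76} to the $\GL(\sX)$-invariant map $x\mapsto x(\sX)$. We get a subspace $I$ of rank $t$ and a nonzero distribution satisfying \eqref{eq:equiv} on the set of surjections $\sX\to I$. This set is an open $\GL(\sX)$-orbit in $\Hom(\sX,I)$, and the additive Haar measure on it transforms by $|\Nrd g|^{-2t}$. So the distribution is the Haar measure multiplied by a nonzero function which transforms by a character of modulus $|\Nrd g|^{w-2t}$. That character must be trivial on the stabilizer of a point $x$. The stabilizer contains a copy of $\GL(\ker x)$, and $\ker x\ne0$. Hence $w=2t$, which is impossible because $w$ is odd.
\end{proof}

\section{A fourth moment inequality}\label{sec:moment}

In this section $V$ is any nondegenerate quadratic space of dimension $m$ over $\F=\F_q$, with $q$ odd, and $G=\SO(V)$. Let $\cL_c$ be the space of functions on $G$ spanned by the matrix coefficients of $\ell^2(V^c)$. These spaces increase with $c$. The representations involved were studied by Gurevich and Howe \cite{GH17}. Put
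$$s_c=q^{cm-c(c+1)/2}.$$

\begin{theorem}\label{thm:moment}
If $m\ge80c$, then every $h\in\cL_c$ satisfies
$$\|h\|_4^4\le Cs_c\|h\|_2^4,$$
where $C$ depends only on $m$.
\end{theorem}

The indicator function of the stabilizer of $c$ orthonormal vectors shows that the power of $q$ is optimal. Related inequalities for linear maps and special linear groups are proved in \cite{EKL23, EvKL24}, with factors of the form $q^{O(c^2)}$. Such a factor would change the exponent in Theorem~\ref{thmA}, so we have to avoid it. We will write the fourth moment as a sum over Lagrangian subspaces, in the spirit of \cite{GNW21}, and estimate the leading terms by an interpolation argument of Stein--Tomas type.

\subsection{The finite Weil representation}
Put $Q=q^m$. For a symplectic space $W$ of dimension $2r$ over $\F$, let $\cF_W$ be the irreducible representation of the Heisenberg group of $V\otimes W$ with a fixed nontrivial central character $\psi$. Each $y\in V\otimes W$ acts on it by a unitary operator $T(y)$, which has trace zero if $y\ne0$. The Weil representation gives commuting actions of $G$ and $\Sp(W)$ which normalize these operators. In the Schr\"odinger model $\cF_W$ is the permutation module $\ell^2(V^r)$. We have $\cF_{W\oplus W'}=\cF_W\otimes\cF_{W'}$.

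Let $I\subset W$ be isotropic. Identify $\Hom(I,V)$ with the group of characters of $V\otimes I$, and let $P_{I,\alpha}$ be the projection onto the $\alpha$-eigenspace of $T(V\otimes I)$. The projection $P_I=P_{I,0}$ is the average of $T(y)$ over $V\otimes I$. Its range is isomorphic to $\ell^2(V^{r-\dim I})$ as a $G$-module. In this section $\|\cdot\|$ applied to an operator means the Hilbert--Schmidt norm. We record four facts.

\medskip

(W1) \emph{If the pairing between $I$ and $I'$ has rank $j$, then $P_{I,\alpha}P_{I',\alpha'}$ has operator norm at most $Q^{-j/2}$. It vanishes unless $\alpha=\alpha'$ on $I\cap I'$.} For the first claim, replace $I$ and $I'$ by $j$-dimensional subspaces in duality. On the tensor factor attached to their sum, the two operators project onto a delta function and onto a character of $V^j$. The second claim is clear.

\medskip

(W2) \emph{If $m\ge8r+2$, then $\sum_{s\in\Sp(W)}|\tr(s|\cF_W)|\le2Q^r$.} Indeed, the trace has modulus $Q^{r-j/2}$ when $s-1$ has rank $j$ \cite{Ho73}, and there are at most $q^{4rj}$ such $s$.

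\medskip

(W3) \emph{If $m\ge4r+2$, then the projection $P_G$ onto the $G$-invariant vectors satisfies $P_G\le2\sum_\Lambda P_\Lambda$, where $\Lambda$ runs over the Lagrangian subspaces of $W$.} The $P_\Lambda$ have rank one. In $\ell^2(V\otimes\F^r)$ their ranges are spanned by the functions $\mathbf 1_{V\otimes R}(x)\psi(\sum t_{ij}(x_i,x_j))$, where $R\subset\F^r$ is a subspace and $t_{ij}\in\F$. By Witt's theorem, the $G$-orbit of $x$ is determined by its linear relations and its Gram matrix. So these functions span the invariants. Given $\Lambda$, there are at most $q^{2rj}$ Lagrangians meeting it in codimension $j$. By (W1), the Gram matrix of the normalized functions differs from the identity by at most $\sum_{j\ge1}q^{2rj}Q^{-j/2}\le\frac12$ in operator norm. This proves the claim.

\medskip

(W4) \emph{Let $\Lambda\subset W'\oplus W''$ be Lagrangian, with $\dim W'=\dim W''=2r$. The spaces $I'=\Lambda\cap W'$ and $I''=\Lambda\cap W''$ have the same dimension $r-e$, and}
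$$|\tr(P_\Lambda(x'\otimes x''))|\le Q^{-e}\,\|P_{I'}x'P_{I'}\|\,\|P_{I''}x''P_{I''}\|$$
\emph{for all operators $x'$ on $\cF_{W'}$ and $x''$ on $\cF_{W''}$.} Indeed, since $\tr T(y)=0$ for $y\ne0$, the two partial traces of $P_\Lambda$ are $Q^{-e}P_{I'}$ and $Q^{-e}P_{I''}$. So $P_\Lambda$ projects onto a vector $Q^{-e/2}\sum_l u_l'\otimes u_l''$, where $u_l'$ and $u_l''$ are orthonormal bases of the ranges of $P_{I'}$ and $P_{I''}$. Now apply the Cauchy--Schwarz inequality.

\medskip

From now on $\dim W=2c\ge2$ and $m\ge80c$. Let $n_i$ be the number of injective linear maps $\F^i\to W$ with isotropic image. Then
\begin{equation}\label{eq:frames}
n_i\le n_c=|\Sp(W)|\,q^{-c(c+1)/2}.
\end{equation}

\begin{lemma}\label{lem:sieve}
Let $b$ be an operator on $\cF_W$ which commutes with $\Sp(W)$ and satisfies $P_\ell b=0$ for every line $\ell\subset W$. If $E\subset W$ is isotropic of dimension $i=c-t$, then
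$$N_i:=\sum_{\alpha,\beta}\|P_{E,\alpha}bP_{E,\beta}\|^4\le4q^{6ct}\,|\GL_i(\F)|\,n_i^{-2}\,\|b\|^4.$$
\end{lemma}

\begin{proof}
Let $E$ vary, and consider the triples $x=(E,\alpha,\beta)$ for which $b_x=P_{E,\alpha}bP_{E,\beta}$ is nonzero. By the assumption on $b$, the map $\alpha$ is injective. The group $\Sp(W)$ permutes the triples. On an orbit $O$ the subspace $\alpha(E)\subset V$ is constant, and $x\in O$ is determined by the embedding $\alpha^{-1}:\alpha(E)\to W$. Thus $O$ has $n_i$ elements, of which $|\GL_i(\F)|$ lie over each $E$. The norm $\lambda_O=\|b_x\|$ is constant on $O$. Hence
$$N_i=|\GL_i(\F)|\,\Sigma,\qquad\text{where }\Sigma=\sum_O\lambda_O^4.$$

Put $e_x=b_x/\|b_x\|$. For a fixed $E$ these operators are orthonormal. Write $\rk(E,E')$ for the rank of the pairing between $E$ and $E'$, and define matrices indexed by the orbits by
$$B_j(O,O')=\frac1{n_i}\sum_{\substack{x\in O,\ x'\in O'\\ \rk(E,E')=j}}\langle e_x,e_{x'}\rangle.$$

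Suppose that $\rk(E,E')=j$. Then $E+(E'\cap E^\perp)$ is isotropic and so has dimension at most $c$. It follows that $E\cap E'$ contains a subspace $E_0$ of codimension $w=\min(i,j+t)$ in $E$. Given $E$, there are at most $q^{cw}$ choices of $E_0$, and then at most $q^{2cw}$ choices of $E'$. By orthonormality over each $E$ and the Schur test,
$$\|B_j\|_{\ell^2\to\ell^2}\le q^{3c(j+t)}.$$

Next fix $x$, $O'$ and $E_0$. If $\langle e_x,e_{x'}\rangle\ne0$, then $\alpha'=\alpha$ on $E_0$ by (W1). This prescribes $\alpha'^{-1}$ on a subspace of codimension $w$, which leaves at most $q^{2cw}$ choices of $x'\in O'$. Applying (W1) on both sides gives $|\langle e_x,e_{x'}\rangle|\le Q^{-j}$. Therefore
$$\|B_j\|_{\ell^1\to\ell^\infty}\le Q^{-j}q^{3c(j+t)}.$$
By the Riesz--Thorin theorem,
$$\sum_j\|B_j\|_{\ell^{4/3}\to\ell^4}\le q^{3ct}\sum_{j\ge0}\big(q^{3c}Q^{-1/2}\big)^j\le2q^{3ct}.$$

Let $y=\sum_x\|b_x\|^3e_x$. The vector $(\lambda_O^3)$ has $\ell^{4/3}$-norm $\Sigma^{3/4}$, so the last estimate gives $\|y\|^2\le2n_iq^{3ct}\Sigma^{3/2}$. On the other hand, $\langle y,b\rangle=n_i\Sigma$. By the Cauchy--Schwarz inequality, $\Sigma^{1/2}\le2q^{3ct}n_i^{-1}\|b\|^2$.
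\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moment}]
The case $c=0$ is trivial. By induction on $c$ and the triangle inequality, we may assume that $h$ is real and orthogonal to $\cL_{c-1}$.

\medskip

{\bf 1.} We first pass to operators. Write $h(g)=\tr(ga)$, where $a$ belongs to the algebra of operators on $\cF_W$ generated by $G$. The operator $a$ vanishes on the isotypic components that occur in $\ell^2(V^{c-1})$. Hence $aP_\ell=P_\ell a=0$ for every line $\ell$.

Let $\theta$ be an irreducible constituent of the $G$-module $\cF_W$, of multiplicity $m_\theta$. Choose an irreducible $\Sp(W)$-module $\sigma$ in its multiplicity space. Then $\sigma$ occurs in $\cF_W$ at least $\dim\theta$ times, and $\dim\sigma\le m_\theta$. By (W2), $\dim\theta\le2m_\theta Q^c/|\Sp(W)|$. If $a_\theta$ denotes the $\theta$-isotypic block of $a$, then $\|h\|_2^2=\sum_\theta m_\theta\|a_\theta\|^2/\dim\theta$ by Schur orthogonality. Thus
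\begin{equation}\label{eq:HS}
\|a\|^2\le2Q^c\,|\Sp(W)|^{-1}\|h\|_2^2.
\end{equation}

On $\cF_W^{\otimes4}=\cF_{W^4}$, the polar decomposition and the Cauchy--Schwarz inequality give
$$\|h\|_4^4=\tr(P_Ga^{\otimes4})\le\tr(P_G|a|^{\otimes4})^{1/2}\,\tr(P_G|a^*|^{\otimes4})^{1/2}.$$
By (W3), for $b=|a|$ or for $b=|a^*|$ we have
\begin{equation}\label{eq:lag}
\|h\|_4^4\le2\sum_{\Lambda}\tr(P_\Lambda b^{\otimes4}),
\end{equation}
where $\Lambda$ runs over the Lagrangians in $W^4=W_1\oplus\dots\oplus W_4$. The operator $b$ satisfies the assumptions of Lemma~\ref{lem:sieve}, and $\|b\|=\|a\|$. Only the Lagrangians with $\Lambda\cap W_l=0$ for all $l$ contribute to the sum.

\medskip

{\bf 2.} We estimate one term. For $l=2,3,4$, the space $\Lambda\cap(W_1\oplus W_l)$ is the graph of an injective map $\phi_l:L_l\to W_l$, where $L_l\subset W_1$. Since $\Lambda$ is isotropic, $L_2,L_3,L_4$ are pairwise orthogonal. So the least of their dimensions is $c-u$ for some $u\ge0$. Suppose, for example, that it is attained by $L_2$.

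Both $L_2$ and $L_4$ lie in $L_3^\perp$, which has dimension at most $c+u$. Hence $L_2\cap L_4$ has codimension at most $2u$ in $L_2$, and the same holds for $L_2\cap L_3$. Put $t=\min(c,5u)$. We can then choose a subspace $E\subset L_2\cap L_3\cap L_4$ of dimension $i=c-t$. It is isotropic because $L_2\perp L_3$, and therefore the spaces $\phi_lE$ are isotropic too.

Apply (W4) to $W'=W_1\oplus W_2$ and $W''=W_3\oplus W_4$, for which $e=c+u$. The spaces $I'$ and $I''$ contain
$$\{(x,\phi_2x):x\in E\}\quad\text{and}\quad\{(\phi_3x,-\phi_4x):x\in E\},$$
respectively. Each of these is conjugate under $\Sp(W)\times\Sp(W)$ to the space $D=\{(x,-x):x\in E\}$. We have $P_D=\sum_\alpha P_{E,\alpha}\otimes P_{E,\alpha}$, and so $\|P_D(b\otimes b)P_D\|^2=N_i$. Since $b$ commutes with $\Sp(W)$, we conclude that
\begin{equation}\label{eq:term}
\tr(P_\Lambda b^{\otimes4})\le Q^{-c-u}N_i.
\end{equation}

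\medskip

{\bf 3.} We count the terms with a given $u$. There are $n_i^4/|\GL_i(\F)|$ choices of $E$ and of the three maps $\phi_l|_E$. The three graphs span an isotropic subspace of $\Lambda$ of dimension $3i$. The Lagrangians containing it correspond to those of a symplectic space of dimension $2(c+3t)$. Their number is at most
$$2q^{(c+3t)(c+3t+1)/2}\le2q^{c(c+1)/2+9ct}.$$
By \eqref{eq:term}, Lemma~\ref{lem:sieve} and \eqref{eq:frames}, these terms contribute at most
$$8n_i^2\,q^{c(c+1)/2+15ct}Q^{-c-u}\|b\|^4\le8\,|\Sp(W)|^2q^{-c(c+1)/2}Q^{-c}\,q^{(75c-m)u}\|b\|^4.$$
The sum of $q^{(75c-m)u}$ over $u\ge0$ is at most $2$. Together with \eqref{eq:lag} and \eqref{eq:HS}, this gives $\|h\|_4^4\le128\,s_c\|h\|_2^4$.
\end{proof}

\section{Growth of absolute systoles}\label{sec:absys}

We now give the precise form of the results stated in the introduction. Define $\bar k$ as in Theorem~\ref{thmA}.

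\begin{theorem}\label{thm:main}
Let $M$ be a closed congruence hyperbolic manifold of dimension $n\ge11$, let $1<k=n-c<n$, and let $\p$ be a prime of sufficiently large norm $q$. There are positive constants $a$ and $b$, depending only on $M$, with the following properties.
\begin{itemize}
\item[(i)] We have $\absys_k(M_\p)\le b\,q^{\bar k(\bar k+1)/2}$.
\item[(ii)] If $M$ is of the second type, then every congruence covering $M'$ of $M$ satisfies
$$a\vol(M')\le\absys_{n-1}(M')\le b\vol(M').$$
Every nonzero stationary integral $(n-1)$-varifold in $M$ has mass at least $a_n\vol(M)$, where $a_n>0$ depends only on $n$.
\item[(iii)] If $n+1\ge80c$, then $\absys_k(M_\p)\ge a\,q^{\bar k(\bar k+1)/2}$. The same bound holds for the mass of every nonzero stationary integral $k$-varifold in $M_\p$.
\end{itemize}
\end{theorem}

In view of \eqref{eq:degree}, parts (i) and (iii) give Theorem~\ref{thmA}. Parts (i) and (ii) give Theorem~\ref{thmB}, since closed totally geodesic hypersurfaces exist exactly for the simplest type \cite{LM93, BBKS}.

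\begin{proof}
After treating the upper bounds, we prove a general lower bound and apply it twice.

\medskip

{\bf 1.} The $k$-skeleton of a closed aspherical manifold of dimension at least $k$ is essential \cite[Section~2]{BW24}. Applied to a triangulation lifted from $M$, this gives the upper bound in (ii).

For (i), choose a nondegenerate subspace $\sV'\subset\sV$ which has signature $(\bar k,1)$ at $v_0$. For the second type this is possible because $\bar k+1$ is even. It defines a closed manifold $N$ of dimension $\bar k$ with a totally geodesic immersion into $M$. The covering $N_\p\to N$ induced by $M_\p$ has its deck group in an orthogonal group of dimension $\bar k+1$ over $\F_q$, so its degree is at most $Cq^{\bar k(\bar k+1)/2}$. Lift a triangulation of $N$ to $N_\p$. The image of its $k$-skeleton is essential in $M_\p$, because the covering of $M_\p$ with fundamental group $\pi_1(N_\p)$ retracts onto $N_\p$. This proves (i).

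\medskip

{\bf 2.} Let $X$ be a finite union of congruence manifolds, and assume that $n\ge6c+5$. We claim that, with $C=C(n)$,
\begin{equation}\label{eq:L3}
\Big\|A_R-\sum_{j\le c}a_j(R)\Pi_j\Big\|_{3\to3}\le Ce^{-(c+1/3)R}.
\end{equation}
Take $J=3c$ in \eqref{eq:spec}. Let $p_0,\dots,p_J$ be the Lagrange interpolation polynomials for the nodes $e^{-\lambda_0},\dots,e^{-\lambda_J}$, and put $A_{j,R}=p_j(e^{-\Delta})A_R$. Then $A_R=\sum_jA_{j,R}$. The heat operator is a contraction of $L^2$ and of $L^\infty$, so
$$\|A_{j,R}\|_{\infty\to\infty}\le C,\qquad\|A_{j,R}-a_j(R)\Pi_j\|_{2\to2}\le Ce^{-(3c+1)R}.$$
We use the Riesz--Thorin bound $\|T\|_{3\to3}\le\|T\|_{2\to2}^{2/3}\|T\|_{\infty\to\infty}^{1/3}$. For $j>3c/2$ it gives
$$\|A_{j,R}\|_{3\to3}\le Ce^{-2jR/3}\le Ce^{-(c+1/3)R}.$$

For $j\le3c/2$ consider the operator
$$a_j(R+1)^{-1}A_{j,R+1}-a_j(R)^{-1}A_{j,R}.$$
Its norm is at most $Ce^{(j-3c-1)R}$ on $L^2$ and $Ce^{jR}$ on $L^\infty$, hence at most $Ce^{(j-2c-2/3)R}$ on $L^3$. The last exponent is negative, and $a_j(R)^{-1}A_{j,R}$ tends to $\Pi_j$ on $L^2$. Summing over $R,R+1,\dots$ we get
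$$\|A_{j,R}-a_j(R)\Pi_j\|_{3\to3}\le Ce^{-(2c+2/3)R}.$$
Taking $R=1$ shows that $\|\Pi_j\|_{3\to3}\le C$. So the operators $A_{j,R}$ with $c<j\le3c/2$ have norm at most $Ce^{-(c+1)R}$ on $L^3$, and \eqref{eq:L3} follows.

\medskip

{\bf 3.} Suppose, in addition, that there is an orthogonal decomposition
$$\cE_0\oplus\dots\oplus\cE_c=\cE'\oplus\cE'',\qquad\cE''\subset\cE_c,$$
into subspaces stable under complex conjugation, and a number $D$, such that
\begin{equation}\label{eq:hyp}
\|F\|_4^4\le D\|F\|_2^4\ \text{ for }F\in\cE',\qquad\int_XF^3=0\ \text{ for }F\in\cE''.
\end{equation}
We claim that every nonzero stationary $k$-varifold satisfying \eqref{eq:conc} has mass
\begin{equation}\label{eq:lower}
\mu(X)\ge\frac{\epsilon\vol(X)}{C(n)\,D}.
\end{equation}

Let $f=f_\mu$, and let $\Pi'$ and $\Pi''$ be the projections onto $\cE'$ and $\cE''$. By duality $\|\Pi'\|_{4/3\to4}\le D^{1/2}$. Interpolation with $\|\Pi'\|_{2\to2}\le1$ gives $\|\Pi'\|_{3/2\to3}\le D^{1/3}$. Put $F=a_c(R)\Pi''f$, which is a real function. By \eqref{eq:L3},
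$$\|A_Rf-F\|_3\le\delta:=Ce^{-(c+1/3)R}\|f\|_3+D^{1/3}\|f\|_{3/2}.$$
By \eqref{eq:mono} we have $A_Rf\ge\kappa e^{-cR}f\ge0$. Hence the negative and positive parts of $F$ satisfy
$$\|F_-\|_3\le\delta,\qquad\|F_+\|_3\ge\kappa e^{-cR}\|f\|_3-\delta.$$
These two norms are equal, because $\int F^3=0$. Thus $\kappa e^{-cR}\|f\|_3\le2\delta$. Fix $R=R(n)$ so large that the first term of $\delta$ is absorbed by the left hand side. By H\"older's inequality,
$$\|f\|_3\le CD^{1/3}\|f\|_{3/2}\le CD^{1/3}\|f\|_1^{1/2}\|f\|_3^{1/2}.$$
So $\|f\|_3\le CD^{2/3}\|f\|_1$, and
$$\epsilon\|f\|_1\le\|f\|_2^2\le\|f\|_1^{1/2}\|f\|_3^{3/2}\le CD\|f\|_1^2.$$
By \eqref{eq:mass}, this is \eqref{eq:lower}.

\medskip

{\bf 4.} We prove (ii). Let $X$ be any congruence manifold of the second type. Take $c=1$, $\cE'=\cE_0$, $\cE''=\cE_1$ and $D=1$. A function $F\in\cE_1$, extended by zero to the adelic quotient, is a finite sum of eigenfunctions with eigenvalue $\lambda_1$ lying in automorphic representations. By Proposition~\ref{prop:rank} these have theta rank at most $1$. A representation of rank $0$ is a character, since $\G(K)$ is dense in $\G(K\otimes_\Q\R)$, and so it has eigenvalue $0$. Hence all the ranks equal $1$, and $\int F^3=0$ by Proposition~\ref{prop:cubic}. Thus \eqref{eq:hyp} holds. Both lower bounds in (ii) now follow from \eqref{eq:lower} and Proposition~\ref{prop:geom}.

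\medskip

{\bf 5.} We prove (iii). Take $X=X_{U(\p)}$ and put $\bar c=n-\bar k$. Let $\cE'$ be the part of $\cE_0\oplus\dots\oplus\cE_c$ which lies in the representations of theta rank at most $\bar c$, and let $\cE''$ be its orthogonal complement. If $\bar c=c$, then $\cE''=0$ by Proposition~\ref{prop:rank}. Otherwise $M$ is of the second type, $c$ is odd and $\bar c=c-1$. The same proposition then shows that $\cE''$ is contained in $\cE_c$ and lies in representations of rank exactly $c$. In both cases the second condition in \eqref{eq:hyp} holds, by Proposition~\ref{prop:cubic}.

Let $F\in\cE'$. For $x\in X$ consider the function $h_x(g)=F(xg)$ on $\SO(V)$, and put $u_F(x)=\|h_x\|_2^2$. By Lemma~\ref{lem:level}, $h_x$ is the orthogonal sum of an element of $\cL_{\bar c}$ and of the product of such an element with the spinor character. Theorem~\ref{thm:moment} gives $\|h_x\|_4^4\le Cs_{\bar c}\,u_F(x)^2$. Integrating over $x$, we obtain
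$$\|F\|_4^4\le Cs_{\bar c}\,\|u_F\|_\infty\|F\|_2^2.$$

To bound $u_F$, write $F=\sum_{j\le c}F_j$ with $F_j\in\cE_j$. From $F_j=a_j(1)^{-1}A_1F_j$ we get $|F_j|^2\le CA_1|F_j|^2$, and hence $u_{F_j}\le CA_1u_{F_j}$. The function $u_{F_j}$ descends to the fixed compact orbifold $X_U$, on which $A_1$ is bounded from $L^1$ to $L^\infty$. So $u_{F_j}\le C\|F_j\|_2^2$, and therefore $u_F\le C\|F\|_2^2$ with $C$ independent of $\p$.

Thus \eqref{eq:hyp} holds with $D=Cs_{\bar c}$. Regard a varifold in $M_\p$ as a varifold in $X$; this does not affect \eqref{eq:conc}. By \eqref{eq:degree},
$$\vol(X)/s_{\bar c}\ge\vol(M_\p)/s_{\bar c}\asymp q^{m(m-1)/2-\bar cm+\bar c(\bar c+1)/2}=q^{\bar k(\bar k+1)/2}.$$
Now (iii) follows from \eqref{eq:lower} and Proposition~\ref{prop:geom}.
\end{proof}

We add some remarks on the scope of the theorem.

\subsection{}\label{rem:cong}
The congruence assumption in part (ii) cannot be dropped. Manifolds of the second type have congruence coverings with positive first Betti number \cite{LM93}. A nonseparating hypersurface in such a covering lifts to all the cyclic coverings dual to it, so $\absys_{n-1}$ is bounded along them.

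\subsection{}
The image of an essential set under a finite covering is essential. It follows that Theorem~\ref{thmA} remains true for coverings of the $M_\p$ of bounded degree. In particular, it applies when the base is an arbitrary finite covering of $M$. It also applies when the principal congruence subgroups are defined through the spin group, as they are in \cite{BW24}.

\subsection{}
We have not tried to optimize the constant $80$. However, the method sees only the eigenvalues below $\rho^2$, so it cannot reach the middle dimension. We do not know whether this limitation is real.

\begin{question*}
Let $M$ be of the simplest type. Does the formula of Theorem~\ref{thmA} hold for all $2\le k<n$? For large $\p$, is $\absys_k(M_\p)$ attained by a totally geodesic submanifold?
\end{question*}

\section{Homological systoles}\label{sec:homsys}

For $A=\Z$ or $\Z_p$, let $\sys_k(M;A)$ be the infimum of the volumes of the cycles which represent nonzero classes in $H_k(M;A)$. The support of such a cycle is essential, so all our lower bounds apply to $\sys_k$. Matching upper bounds require a nontrivial geodesic cycle.

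\begin{cor}
Let $M$ be of the simplest type and let $\frac{79}{80}n\le k<n$. Suppose that the totally geodesic $k$-manifold $N\to M$ attached to some subspace of $\sV$ is nonzero in $H_k(M;\Q)$. Then
$$\sys_k(M_\p;\Z)\asymp d_\p^{\;k(k+1)/n(n+1)}.$$
\end{cor}

\begin{proof}
The lower bound follows from Theorem~\ref{thmA}. The class of $N_\p$ projects to a nonzero multiple of the class of $N$, so it is nontrivial. Its volume was estimated in part~1 of the proof of Theorem~\ref{thm:main}.
\end{proof}

Congruence manifolds satisfying this assumption were constructed by Millson and Raghunathan \cite{MR81}. For the second type we obtain systolic freedom in the dimensions $(1,n-1)$, including with coefficients in $\Z_2$.

\begin{cor}
Let $M$ be of the second type with $n\ge11$. Then for $A=\Z$ or $\Z_p$ and all primes $\p$ of large norm,
$$\sys_1(M_\p;A)\,\sys_{n-1}(M_\p;A)\ge a\vol(M_\p)\log\vol(M_\p),$$
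where $a>0$ depends only on $M$.
\end{cor}

\begin{proof}
Combine Theorem~\ref{thm:main}(ii) with the logarithmic lower bound for the length of closed geodesics \cite[Proposition~16]{GL14}.
\end{proof}

Both systoles are finite as soon as $M$ has positive first Betti number, which by \cite{LM93} can be arranged in every commensurability class.

\end{document}
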